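\documentclass{amsart}
\usepackage{amssymb}

\def\bC{\mathbf{C}}
\def\bR{\mathbf{R}}
\def\bZ{\mathbf{Z}}
\def\fH{\mathfrak{H}}
\def\fm{\mathfrak{m}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}
\def\sh{\mathsf{h}}
\def\sk{\mathsf{k}}
\def\eps{\varepsilon}
\def\si{\sigma}
\def\om{\omega}
\def\la{\langle}
\def\ra{\rangle}
\def\up{\uparrow}
\def\dn{\downarrow}
\def\indc{\mathbf{1}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dG}{\mathrm{d}\Gamma}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}

\title[Kinetic Limit of the Hubbard Model]{The Quantum Boltzmann Equation and Thermalization\\ for the Hubbard Model in High Dimension}
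\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the nonlinear Boltzmann--Nordheim equation from the Schr\"odinger dynamics of the Hubbard model on the $d$-dimensional cubic lattice, in the limit where first $d\to\infty$ and then the coupling constant $U$ tends to $0$. The initial state is quasi-free and may be far from equilibrium. The Hamiltonian contains no randomness, and nothing is assumed about the state at positive times. On every bounded interval of the kinetic time $U^2t$, the energy distribution of the particles is within $O(U)$ of the solution of the kinetic equation, uniformly in the volume, as soon as $\log d$ exceeds a constant times $U^{-2}$. In infinite dimension, the convergence as $U\to0$ is uniform over all $t\ge0$. Hence the system relaxes to a Fermi--Dirac distribution and stays there, up to an error that vanishes with $U$. The proof adapts the iterated commutator estimates used by Golse, Jin and Paul for the random batch method.
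\end{abstract}

\keywords{Hubbard model, Quantum Boltzmann equation, Weak coupling limit, Thermalization, Commutator estimates}

\subjclass{82C40, 82C10 (82C20, 35Q20)}

\maketitle

\section{Introduction}

Let $\Lambda:=(\bZ/L\bZ)^d$ with $L\ge3$. The Hubbard Hamiltonian for fermions with spin $\si\in\{\up,\dn\}$ on $\Lambda$ is
\begin{equation}\label{Ham}
H:=-\frac1{\sqrt{2d}}\sum_{x\sim y}\sum_\si c_{x\si}^*c_{y\si}+U\sum_{x\in\Lambda}n_{x\up}n_{x\dn}\,,\qquad n_{x\si}:=c_{x\si}^*c_{x\si}\,,
\end{equation}
where the first sum runs over ordered pairs of nearest neighbors. The factor $1/\sqrt{2d}$, due to Metzner and Vollhardt \cite{MV}, gives unit variance to the one-particle energy
$$
E(k):=-\sqrt{2/d}\,(\cos k_1+\ldots+\cos k_d)\,.
$$
As $d\to\infty$, the density of states tends to $\rho(E):=(2\pi)^{-1/2}e^{-E^2/2}$.

When $U=0$, the occupation number of each momentum $k$ is conserved. For small $U$, these numbers are expected to evolve on the time scale $\tau=U^2t$ according to the kinetic equation of Nordheim \cite{Nordheim}. In high dimension, conservation of momentum formally drops out of the collision integral \cite{MH}. For occupation numbers of the form $F(\tau,E(k))$, the equation becomes
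\begin{equation}\label{Boltz}
\partial_\tau F=Q(F)\,,\quad Q(F)(E_1):=2\pi\iint\big(\tilde F_1\tilde F_2F_3F_4-F_1F_2\tilde F_3\tilde F_4\big)\rho_2\rho_3\rho_4\,dE_3dE_4\,.
\end{equation}
Here $\tilde F:=1-F$, the index $j$ means evaluation at $E_j$, and $E_2:=E_3+E_4-E_1$. The physicists' account of thermalization in the weakly coupled, infinite-dimensional Hubbard model rests on this equation \cite{MK,SK,Aoki}.

Our purpose is to deduce \eqref{Boltz} from the dynamics generated by \eqref{Ham}, with an error that is

(a) explicit on every bounded interval of kinetic times, and independent of $L$, and

(b) small uniformly in $t\in[0,+\infty)$ once the limit $d\to\infty$ has been taken.

Property (a) is the kinetic limit. It leaves open the possibility that the system drifts away from equilibrium on some longer time scale. Property (b) excludes this, and thereby turns the $H$-theorem for \eqref{Boltz} into a statement on the Hamiltonian system. In both cases the dimension must be large in terms of $1/U$. We do not prove the kinetic limit at fixed $d$.

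The derivation of the Nordheim equation from many-body quantum mechanics is an old problem. Hugenholtz \cite{Hugenholtz} analyzed the perturbation series. Erd\H{o}s, Salmhofer and Yau \cite{ESY} obtained the equation under the assumption that the state remains quasi-free in a restricted sense. Lukkarinen and Spohn \cite{LS} formulated the kinetic conjecture for lattice models, and the Hubbard model is treated formally in \cite{FLMS}. The rigorous results include term-by-term convergence for Maxwell--Boltzmann statistics \cite{BCEP}, a derivation conditional on regularity bounds for the $N$-body solution \cite{ChenHolmer}, and the identification of collision terms as leading corrections near a Fermi ball \cite{CardenasChen}. The corresponding classical problems have been solved on long time intervals, for waves in \cite{DengHani} and for hard spheres in \cite{DHM}. We know of no earlier unconditional derivation of the nonlinear equation, up to kinetic times, for a deterministic lattice fermion model in finite or infinite dimension.

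The limit $d\to\infty$ is the domain of dynamical mean-field theory \cite{GKKR,Aoki}. See \cite{CKP} for the analysis of an approximate form of its equations, and \cite{FPP} for a large-$d$ limit of the Bose--Hubbard dynamics on bounded time intervals. As an intermediate step, we justify one version of the cavity argument of \cite{GKKR,Gramsch}. That step produces constants which grow with time, and it says nothing by itself about times of order $U^{-2}$ or longer.

Our starting point is the error analysis of the random batch method by Golse, Jin and Paul \cite{GJP}. They compare two dynamics on a test observable evolved in the Heisenberg picture. Independence disposes of the first order term in the Duhamel formula. The remainder is a double commutator, and the norms of simple and double commutators are propagated uniformly in the size of the system. Here, the independent objects are the parallel layers obtained by cutting all bonds in one direction. A second propagation estimate for commutator norms, uniform in time, then yields the collision integral. The other borrowed ingredients are credited where they appear.

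\section{Mathematical Setting and Main Result}

Denote by $h$ the hopping matrix in \eqref{Ham}, that is, the Fourier multiplier by $E(k)$ on $\ell^2(\Lambda)$. The symbol $\int dk$ stands for the average over $k\in\frac{2\pi}L\Lambda$. For $f\in\ell^2(\Lambda)$, set
$$
c_\si(f):=\sum_x\overline{f(x)}c_{x\si}\,,\qquad\text{so that }\quad\{c_\si(f),c_{\si'}(g)^*\}=\delta_{\si\si'}\la f,g\ra\,,\quad\|c_\si(f)\|=\|f\|\,.
$$
Given $F^{in}:\bR\to[0,1]$, the initial state $\om$ is the gauge-invariant quasi-free state with
$$
\om(c_{\si'}(g)^*c_\si(f))=\delta_{\si\si'}\la f,F^{in}(h)g\ra\,.
$$
In other words, the modes $(k,\si)$ are occupied independently, with probabilities $F^{in}(E(k))$. With $e_k$ the normalized plane wave, the occupation numbers at time $t$ are
$$
N(t,k):=\om\big(e^{itH}c_\si(e_k)^*c_\si(e_k)e^{-itH}\big)\in[0,1]\,.
$$
They do not depend on $\si$. Since the set of momenta changes with $d$ and $L$, we study the \emph{energy distribution} $\cN(t)$, which is the measure on $\bR$ given by
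$$
\int\varphi\,d\cN(t):=\int\varphi(E(k))N(t,k)\,dk\,.
$$
For a bounded function $p$ on $\bR$ and a finite signed measure $\lambda$, we set
$$
|||p|||:=\sup_{r\in\bR}e^{-4|r|}|p(r)|\,,\qquad|||\lambda|||:=|||\hat\lambda|||\,,\quad\text{ where }\hat\lambda(r):=\int e^{-irE}d\lambda(E)\,.
$$
On positive measures with mass and second moment at most $1$, this norm metrizes weak convergence.

Under $dk$, the variables $-\sqrt2\cos k_\mu$ are independent, bounded and centered, with variance $1$. The Berry--Esseen theorem for Lipschitz test functions (see Chapters 3 and 4 in \cite{CGS}) gives an absolute constant $C$ such that
\begin{equation}\label{CLT}
\left|\int\varphi(E(k))\,dk-\int\varphi\rho\,dE\right|\le C\Lip(\varphi)\,d^{-1/2}\,.
\end{equation}

Next, write the collision integral as
$$
Q(F)=(1-F)R[F]-FR[1-F]\,,\quad R[F](E_1):=2\pi\iint\tilde F_2F_3F_4\,\rho_2\rho_3\rho_4\,dE_3dE_4\,.
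$$
The map $R$ is locally Lipschitz on $L^\infty(\bR)$, and $0\le R[F]\le\sqrt{2\pi}$ when $0\le F\le1$. Hence, for each measurable initial datum with values in $[0,1]$, equation \eqref{Boltz} has a unique global solution in $L^\infty(\bR)$, and this solution has values in $[0,1]$. (Truncate the argument of $R$ to $[0,1]$; the signs of the two terms show that the truncation is never active.)

\begin{Thm}\label{T-Main}
Let $F^{in}=\sin^2\vartheta$, where $\vartheta:\bR\to[0,\frac\pi2]$ is Lipschitz continuous, and let $F$ be the solution of \eqref{Boltz} with $F(0)=F^{in}$.

\noindent
(i) There is a constant $C$, depending only on $\Lip(\vartheta)$, such that
\begin{equation}\label{MainEst}
|||\cN(t)-\rho F(U^2t)|||\le C|U|e^{CU^2t}+Ce^{Ct(1+U^2t)}d^{-1/8}
\end{equation}
for all $d\ge1$, $L\ge3$, $U\in\bR$ and $t\ge0$.

\noindent
(ii) Assume that $F^{in}$ is not identically $0$ or $1$. There is a unique Fermi--Dirac distribution $F^{eq}(E)=(1+e^{\beta E+\beta'})^{-1}$, with $\beta,\beta'\in\bR$, such that
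$$
\int F^{eq}\rho\,dE=\int F^{in}\rho\,dE\,,\qquad\int EF^{eq}\rho\,dE=\int EF^{in}\rho\,dE\,.
$$
As $U\to0$ with $U\ne0$, one has
\begin{align}
\sup_{t\ge0}\,\limsup_{d\to\infty}\,\sup_{L\ge3}\,|||\cN(t)-\rho F(U^2t)|||&\to0\,,\label{Unif}
\\
\limsup_{t\to\infty}\,\limsup_{d\to\infty}\,\sup_{L\ge3}\,|||\cN(t)-\rho F^{eq}|||&\to0\,.\label{Therm}
\end{align}
\end{Thm}

No smallness of $F^{in}-F^{eq}$ is required, and $U$ may have either sign. Statement (i) is property (a): for each $\tau_0>0$, the error is $O(U)$ for $U^2t\le\tau_0$, provided that $\log d\ge C'U^{-2}$, with $C'$ depending only on $\tau_0$ and $\Lip(\vartheta)$. Statement \eqref{Unif} is property (b), and \eqref{Therm} is the approach to equilibrium.

\section{Proof of Theorem \ref{T-Main}}

The argument has seven steps. In the first four, we show that the field at the origin is nearly quasi-free when the interaction is removed at that one site, and we use this to represent the true dynamics. The fifth step proves that the anticommutator of this field decays in time. The sixth proves (i), and the seventh proves (ii).

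The left hand side of \eqref{MainEst} is at most $2$, so we may assume that $|U|\le U_0$, where $U_0\le1$ is an absolute constant chosen in section \ref{SS-Decay}. Fix $T\ge0$. The letter $C$ denotes constants depending only on $\Lip(\vartheta)$, and so do the constants implied by $O(\cdot)$. The letter $\eps$ denotes a quantity of the form
\begin{equation}\label{Eps}
\eps=Ce^{CT(1+U^2T)}d^{-1/8}\,,
\end{equation}
in which $C$ will be increased finitely many times. Factors $Ce^{CT}$ are absorbed in $\eps$ without comment. We write $A^\#$ for either $A$ or $A^*$.

\subsection{Reduction to a product state, and contour ordering}

Set
$$
\nu:=\int F^{in}(E(k))\,dk\,,\quad W_x:=(n_{x\up}-\nu)(n_{x\dn}-\nu)\,,\quad\eta_{x\si}:=(n_{x,-\si}-\nu)c_{x\si}\,.
$$
From now on we replace $n_{x\up}n_{x\dn}$ by $W_x$ in \eqref{Ham}. This changes $H$ by a constant and a multiple of the particle number, and leaves $N(t,k)$ unchanged. Since $n-\nu=(1-\nu)c^*c-\nu cc^*$, the operators $W_x$ and $\eta_{x\si}$ are linear combinations of monomials of degree $4$ and $3$ respectively, with coefficients whose moduli add up to $1$.

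A time argument indicates the Heisenberg evolution. With $\eta_\si(f):=\sum_x\overline{f(x)}\eta_{x\si}$, one has
\begin{equation}\label{Heis}
i\partial_tc_\si(f,t)=c_\si(hf,t)+U\eta_\si(f,t)\,,\qquad\|\eta_\si(f)\|\le\|f\|\,.
\end{equation}
The inequality holds because $\{\eta_\si(f),\eta_\si(f)^*\}=\sum_x|f(x)|^2(n_{x,-\si}-\nu)^2$. Translation invariance and conservation of the particle numbers give
\begin{equation}\label{Dens}
\om(n_{0\si}(t))=\nu\,.
\end{equation}
Let $f_r:=e^{irh}\delta_0$. The function to be estimated is
$$
p(t,r):=\widehat{\cN(t)}(r)=\om(c_{0\si}^*(t)c_\si(f_r,t))\,.
$$
By \eqref{Heis}, the derivative of $u\mapsto c_\si(f_{s-u},u)$ has norm at most $|U|$. Using translation invariance again, we find that
\begin{equation}\label{TwoTime}
|\om(c_{0\si}^*(s)c_\si(f_r,t))-p(t,r+t-s)|\le|U||t-s|\,.
\end{equation}

We now prepare $\om$ from a product state, by the doubling of Araki and Wyss \cite{AW}. Attach an auxiliary mode to each physical mode $(x,\si)$. The one-particle space becomes $\fH:=\ell^2(\Lambda;\bC^4)$. Its modes are labeled $a,b,\ldots$, and $\dG(\sk):=\sum_{a,b}\sk_{ab}c_a^*c_b$. At time $-1$, the system is in the vector $\Omega$ where all physical modes are empty and all auxiliary modes are filled. For each spin, the one-particle Hamiltonian is
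$$
\sh(t):=\begin{pmatrix}0&\vartheta(h)\\ \vartheta(h)&0\end{pmatrix}\ \text{ for }-1\le t<0\,,\qquad\sh(t):=\begin{pmatrix}h&0\\0&0\end{pmatrix}\ \text{ for }t\ge0\,,
$$
and the interaction is switched on at $t=0$. At that time the state of the physical modes is quasi-free with covariance $\sin^2\vartheta(h)$, so that it equals $\om$.

We shall use several Hamiltonians of the form
\begin{equation}\label{GenHam}
\dG(\sh_0(t))+\cW(t)\,,\qquad\cW(t)=\sum_xU_x(t)W_x\,,\quad|U_x(t)|\le1\,,
\end{equation}
all piecewise constant in time. If $\mathsf u(t,s)$ is the unitary propagator, we set $\cU(s,t)A:=\mathsf u(t,s)^*A\,\mathsf u(t,s)$.

Following Keldysh \cite{Keldysh}, we run through $[-1,T]$ forward and then backward. For $z\in\cC:=[-1,2T+1]$, set
$$
\bar z:=2T-z\,,\quad t(z):=\min(z,\bar z)\,,\quad A(z):=\cU(-1,t(z))A\,,\quad\oint:=\int_{-1}^T-\int_T^{2T+1}.
$$
Functions of time are regarded as functions on $\cC$ through $t(z)$. A \emph{string} is a formal product $\cB=A_1(z_1)\cdots A_n(z_n)$ of even or odd operators. To define $\la\cB\ra$, reorder the factors so that the $z_j$ decrease from left to right, keeping the written order in case of ties. Then multiply by the sign of the permutation of the odd factors, and take the expectation in $\Omega$. For each ordering, $\la\cB\ra$ is continuous in the $z_j$, so that ties are limits of configurations without ties.

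If $\theta K(t)$ is added to the Hamiltonian, with $K(t)$ even and self-adjoint, the Dyson expansion of each propagator gives
\begin{equation}\label{Dyson}
\la\cB\ra_\theta=\sum_{j\ge0}\frac{(-i\theta)^j}{j!}\oint\cdots\oint\la K(u_1)\cdots K(u_j)\cB\ra_0\,du_1\ldots du_j\,.
\end{equation}

A kernel $G(z,u)$ on $\cC^2$ is called \emph{causal} if
$$
G(z,u)=G(\bar z,u)\ \text{ when }t(z)>t(u)\,,\qquad G(z,u)=G(z,\bar u)\ \text{ when }t(u)>t(z)\,.
$$
These reflections do not change the order of the two arguments on $\cC$. Hence $\indc_{u\le z}$ and all two-point functions $\la A_1(z)A_2(u)\ra$ are causal, and so are their products with functions of $t(u)$. We write $(G*D)(z):=\oint G(z,u)D(u)du$.

\begin{Lem}\label{L-Volterra}
Let $G$ be a causal kernel whose values are operators on $\fH$ of norm at most $\kappa$. If $D,Z:\cC\to\fH$ are bounded and measurable, and $D=G*D+Z$, then
$$
\sup\|D\|\le e^{4\kappa(T+1)}\sup\|Z\|\,.
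$$
\end{Lem}

\begin{proof}
Set $D^-(t):=D(t)-D(2T-t)$ for $t\le T$, and let $t(z)=t$. In $(G*D)(z)$, the contribution of $\{t(u)<t\}$ is the same for $z$ and $\bar z$. The contribution of $\{t(u)>t\}$ is $\int_t^TG(z,u)D^-(u)du$. Hence
$$
\|D^-(t)\|\le2\sup\|Z\|+2\kappa\int_t^T\|D^-(u)\|du\,,
$$
and $\|D^-(t)\|\le2e^{2\kappa(T-t)}\sup\|Z\|$ by Gronwall's lemma. Therefore
$$
\max_{t(z)=t}\|D(z)\|\le e^{2\kappa(T+1)}\sup\|Z\|+2\kappa\int_{-1}^t\max_{t(u)=s}\|D(u)\|\,ds\,,
$$
and we apply Gronwall's lemma once more.
\end{proof}

\subsection{First and second order commutator estimates}

The next lemma plays the role of the estimates in sections 3.4 and 3.5 of \cite{GJP}. Its constants do not depend on $\Lambda$ or on $\sh_0$. The proof approximates evolved observables by polynomials of low degree over successive short time intervals, as Kuwahara does for spin systems in \cite{Kuwahara}.

\begin{Lem}\label{L-Comm}
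Add $\theta\,\dG(\sk(t))$ to \eqref{GenHam}, where $\sk(t)$ is self-adjoint and $\|\sk(t)\|\le\delta$. Let $\cB$ be a string of $n$ operators of the form $c(f)^\#$, with $f\in\fH$ and $\|f\|\le1$. Then
$$
|\partial_\theta^l\la\cB\ra_\theta|\le Ce^{CT}(n\delta)^l\qquad\text{ for }l=1,2\text{ and all }\theta\in\bR\,.
$$
\end{Lem}

\begin{proof}
Let $\cP_m$ be the span of the products of at most $m$ operators $c_a^\#$. We claim that, for $A\in\cP_m$,
\begin{equation}\label{Bern}
\begin{aligned}
{}[\dG(\sk),A]&\in\cP_m\,,&\quad\|[\dG(\sk),A]\|&\le m\delta\|A\|\,,
\\
[\cW,A]&\in\cP_{m+2}\,,&\quad\|[\cW,A]\|&\le m\|A\|\,.
\end{aligned}
\end{equation}
The inclusions follow from the Leibniz rule. For the bounds, recall Bernstein's inequality (Theorem 11.1.2 in \cite{Boas}): a finite sum $v$ of exponentials $e^{i\lambda s}$ with $\lambda\in[-R,R]$ satisfies $\sup_\bR|v'|\le R\sup_\bR|v|$. Under conjugation by $e^{is\dG(\sk)}$, each $c_a^\#$ has frequencies in $[-\delta,\delta]$. Under conjugation by $e^{is\cW}$, it has frequencies in $[-1,1]$, because $c_{x\si}$ is multiplied by $e^{-isU_x(n_{x,-\si}-\nu)}$. Thus $A$ has frequencies bounded by $m\delta$ and by $m$ respectively. Bernstein's inequality, applied to matrix elements, gives \eqref{Bern}.

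For $l=0,1,2$, set
$$
\|A\|_{(l)}:=\inf\Big\{\sum_jm_j^l\|A_j\|\ :\ A=\sum_jA_j\,,\ A_j\in\cP_{m_j}\,,\ m_j\ge1\Big\}\,.
$$
Then $\|A\|_{(0)}=\|A\|$, and \eqref{Bern} implies that
\begin{equation}\label{Lose}
\|[\dG(\sk),A]\|_{(l-1)}\le\delta\|A\|_{(l)}\,.
\end{equation}

Let $A\in\cP_m$ and $0\le t-s\le1/(6e)$. Expand $\cU(s,t)A=\sum_{j\ge0}A_j$ in powers of $\cW$. The quadratic part of the dynamics preserves the operator norm and each $\cP_m$. Hence $A_j\in\cP_{m+2j}$, and
$$
\|A_j\|\le\frac{m(m+2)\cdots(m+2j-2)}{(6e)^jj!}\|A\|\le2^{-j}\|A\|\qquad\text{ for }j\ge m\,.
$$
Since $\cU(s,t)$ is an isometry, the partial sum $\sum_{j<m}A_j\in\cP_{3m}$ has norm at most $2\|A\|$. Thus
$$
\|\cU(s,t)A\|_{(l)}\le\Big(2(3m)^l+\sum_{j\ge1}(3j)^l2^{-j}\Big)\|A\|\le72m^l\|A\|\,.
$$
Applying this to each term of a decomposition, and iterating in time, we obtain
\begin{equation}\label{Propag}
\|\cU(s,t)A\|_{(l)}\le Ce^{C(t-s)}\|A\|_{(l)}\qquad\text{ for all }A\text{ and all }s\le t\,.
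\end{equation}

With $K_u:=\dG(\sk(u))$, the Duhamel formula gives
$$
\begin{aligned}
\partial_\theta\,\cU(s,t)A&=i\int_s^t\cU(s,u)[K_u,\cU(u,t)A]\,du\,,
\\
\partial_\theta^2\,\cU(s,t)A&=-2\iint_{s<u<v<t}\cU(s,u)\big[K_u,\cU(u,v)[K_v,\cU(v,t)A]\big]\,du\,dv\,.
\end{aligned}
$$
By \eqref{Lose} and \eqref{Propag}, the $l$-th derivative of each factor of $\cB$ has norm at most $Ce^{CT}\delta^l$. The Leibniz rule concludes the proof.
\end{proof}

\subsection{Using the independence of the layers}

Denote by $\la\cdot\ra'$ the expectation of strings for the dynamics with one-particle Hamiltonian $\sh(t)$ and with the interaction \emph{removed at the origin}, that is, $U_x(t)=U\indc_{t\ge0}\indc_{x\ne0}$.

\begin{Prop}\label{P-Wick}
Let $\cB=\gamma_1(z_1)\cdots\gamma_n(z_n)$, with $n$ odd, $\gamma_j\in\{c_{0\up}^\#,c_{0\dn}^\#\}$ and $t(z_j)\ge0$. Let $\cB_j$ be the string with the $j$-th factor deleted. Define $D(z)\in\fH$ by
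$$
D_a(z):=\la c_a(z)\cB\ra'-\sum_{j=1}^n(-1)^{j-1}\la c_a(z)\gamma_j(z_j)\ra'\la\cB_j\ra'\,.
$$
Then $\|D(z)\|\le Ce^{CT}n^2d^{-1/2}$ for all $z\in\cC$.
\end{Prop}

\begin{proof}
Fix a direction $\mu\in\{1,\ldots,d\}$, and call \emph{layers} the level sets of $x_\mu$. Write $\sh=\sh^\mu+\sk^\mu$, where $\sh^\mu$ retains the matrix elements within each layer. The symbol of $\sh^\mu$ is the average over $k_\mu$ of the symbol of $\sh$. Changing $k_\mu$ changes $E(k)$ by at most $2\sqrt{2/d}$, so that
$$
\|\sk^\mu(t)\|\le Cd^{-1/2}\,.
$$
Let $\Phi^\theta(z)\in\fH$ have components $\la c_a(z)\cB\ra_\theta$, computed with $\sh^\mu+\theta\sk^\mu$ in the place of $\sh$. Testing against unit vectors and using Lemma \ref{L-Comm} shows that
\begin{equation}\label{Taylor}
\|\partial_\theta^l\Phi^\theta(z)\|\le Ce^{CT}n^ld^{-l/2}\,,\qquad l=1,2\,.
\end{equation}

At $\theta=0$, the layers evolve independently from a product state, and each has a definite particle number. The string $\cB$ lives in the layer $x_\mu=0$. In particular, $\Phi^0$ is supported in that layer. By \eqref{Dyson},
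$$
\partial_\theta\Phi_a^\theta(z)\big|_{\theta=0}=-i\oint\sum_{b,b'}\sk^\mu_{bb'}(u)\la c_a(z)c_b^*(u)c_{b'}(u)\cB\ra_0\,du\,.
$$
Let $a$ lie outside the layer $x_\mu=0$. By conservation of the particle number in each layer, a term of this sum vanishes unless $b$ is in the layer of $a$. The mode $b'$ is then in a different layer, which must be $x_\mu=0$ for the same reason. By independence, the remaining expectations factor as $\la c_a(z)c_b^*(u)\ra_0\Phi^0_{b'}(u)$. Therefore
$$
\partial_\theta\Phi^\theta\big|_{\theta=0}=G^\mu*(\sk^\mu\Phi^0)\ \text{ on }\{x_\mu\ne0\}\,,\quad\text{ with }G^\mu_{ab}(z,u):=-i\la c_a(z)c_b^*(u)\ra_0\,.
$$
The kernel $G^\mu$ is causal, and $\|G^\mu(z,u)\|\le1$. Now use Taylor's formula and \eqref{Taylor} with $l=2$. Then replace $\Phi^0$ by $\Phi^1$ in the first order term, using \eqref{Taylor} with $l=1$. This gives
$$
\big\|\indc_{x_\mu\ne0}\big(\Phi^1-G^\mu*(\sk^\mu\Phi^1)\big)(z)\big\|\le Ce^{CT}n^2/d\,.
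$$
The same bound, with $n=1$, applies to each string $\gamma_j(z_j)$. By linearity,
\begin{equation}\label{Layer}
\big\|\indc_{x_\mu\ne0}\big(D-G^\mu*(\sk^\mu D)\big)(z)\big\|\le Ce^{CT}n^2/d\,.
\end{equation}

Next let $a$ be a mode at the origin. As $z$ increases through a point $z_*$, both terms in the definition of $D_a$ jump by
$$
\sum_{j:\,z_j=z_*}(-1)^{j-1}\{c_a,\gamma_j\}\la\cB_j\ra'\,.
$$
Hence $D_a$ is continuous. There is no interaction at the origin, so that $i\partial_zD_a=\pm(\sh D)_a$, with the sign $+$ for $z<T$ and $-$ for $z>T$. If $a$ is physical, then $c_a\Omega=0$ and $D_a(-1)=0$. If $a$ is auxiliary, then $c_a^*\Omega=0$ and $D_a(2T+1)=0$. Let $P_0$ be the projection on the modes at the origin. Integration gives
\begin{equation}\label{Origin}
P_0D=G^0*(P_0\sh D)\,,
\end{equation}
where the causal kernel $G^0(z,u)$ equals $-i\indc_{u\le z}$ on physical modes and $i\indc_{u>z}$ on auxiliary modes. Observe that $\|P_0\sh\|\le\pi/2$, because $\|h\delta_0\|=1$.

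Finally, let $P_\mu$ be the projection on the sites whose first nonzero coordinate is $x_\mu$. The projections $P_0,\ldots,P_d$ are mutually orthogonal and add up to the identity. Thus \eqref{Layer} and \eqref{Origin} give $D=G*D+Z$, with
$$
G(z,u):=G^0(z,u)P_0\sh(u)+\sum_{\mu=1}^dP_\mu G^\mu(z,u)\sk^\mu(u)\,.
$$
By orthogonality, $\|G(z,u)\|^2\le\pi^2/4+\sum_\mu\|\sk^\mu(u)\|^2\le C$ and $\|Z\|\le\sqrt d\cdot Ce^{CT}n^2/d$. Lemma \ref{L-Volterra} gives the result.
\end{proof}

\subsection{Restoring the interaction at the origin}

For $0\le t\le T$ and $f\in\ell^2(\Lambda)$, let $c'_\si(f,t)$ be the physical field evolved from time $-1$ by the dynamics of the previous section. We construct an exactly quasi-free field with the same two-point functions. Take the Fock space of the lattice as a new one-particle space. Let $\mathsf a(\cdot)$ and $\mathsf b(\cdot)$ be the fermionic annihilation operators of two orthogonal copies of it, and let $\om_*$ be their vacuum state. Set
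$$
\phi_\si(f,t):=\mathsf a\big(c'_\si(f,t)^*\Omega\big)+\mathsf b\big(c'_\si(f,t)\Omega\big)^*\,,\qquad\phi_\si(t):=\phi_\si(\delta_0,t)\,.
$$
These fields obey Wick's rule in $\om_*$, and their two-point functions are those of $c'$ in $\Omega$. By the symmetries of the lattice model, these functions are diagonal in spin and do not depend on $\si$. Any two fields $\phi$ anticommute, and the anticommutator of a field $\phi$ with a field $\phi^*$ is a scalar. At equal times they satisfy the canonical relations, so that $\|\phi_\si(f,t)\|=\|f\|$. We set
$$
\alpha_r(t,s):=\{\phi_\si(f_r,t),\phi_\si(s)^*\}\in\bC\,.
$$

Let $V(t)$ be obtained from $W_0$ by substituting $\phi_\si(t)$ for $c_{0\si}$. Define the unitary operators $S(t)$ by $i\partial_tS=UV(t)S$ and $S(0)=1$, and set
$$
\begin{gathered}
\psi_\si(f,t):=S(t)^*\phi_\si(f,t)S(t)\,,\qquad\psi_\si(t):=\psi_\si(\delta_0,t)\,,
\\
\zeta_\si(t):=(\psi_{-\si}(t)^*\psi_{-\si}(t)-\nu)\psi_\si(t)\,.
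\end{gathered}
$$

\begin{Lem}\label{L-Model}
Let $\|f\|\le1$ and $s,t\in[0,T]$. Let $(Y,Y_*)$ be either $(c_{0\si}^*(s),\psi_\si(s)^*)$ or $(\eta_{0\si}^*(s),\zeta_\si(s)^*)$. Then
$$
|\om(c_\si(f,t)Y)-\om_*(\psi_\si(f,t)Y_*)|+|\om(Yc_\si(f,t))-\om_*(Y_*\psi_\si(f,t))|\le\eps\,.
$$
\end{Lem}

\begin{proof}
Consider strings of even length $n$, at nonnegative times, in which one factor is $c_\si(f)$ for some $\si$ and some $\|f\|\le1$, and the others belong to $\{c_{0\up}^\#,c_{0\dn}^\#\}$. Let $\Delta_n$ be the supremum of the distance between $\la\cB\ra'$ and the corresponding contour-ordered expectation of the fields $\phi$ in $\om_*$. This also covers strings located entirely at the origin: either they contain an annihilation operator, or both expectations agree trivially. We may assume that there are no ties, and move $c_\si(f)$ to the first position. Proposition \ref{P-Wick} and Wick's rule for $\phi$ give
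$$
\Delta_n\le Ce^{CT}n^2d^{-1/2}+(n-1)\Delta_{n-2}\,,\qquad\Delta_2=0\,.
$$
Hence $\Delta_n\le Ce^{CT}d^{-1/2}n^{n/2+2}$. Since also $\Delta_n\le2$, we obtain
$$
\Delta_n\le2\Delta_n^{1/4}\le C^{j+1}e^{CT}d^{-1/8}\sqrt{j!}\qquad\text{ for }n\le4j+4\,.
$$

Each product in the statement becomes contour-ordered if its left factor is placed on the backward branch and its right factor on the forward branch. Expand the lattice expectation by \eqref{Dyson}, with $\theta K(t)=U\indc_{t\ge0}W_0$. Expanding $S$ gives the same series for the expectation in $\om_*$, with $\phi$ in the place of $c'$. The difference is at most
$$
Ce^{CT}d^{-1/8}\sum_{j\ge0}\frac{(C|U|T)^j}{\sqrt{j!}}\le\eps\,,
$$
since $\sum_jy^j/\sqrt{j!}\le\sqrt2\,e^{y^2}$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Commutator estimates that are uniform in time}\label{SS-Decay}

A weak local perturbation of a free Fermi field can be controlled for all times when the free anticommutator is integrable in time; see \cite{BM,FMU}. In our case $\alpha_r$ is unknown, because it contains the effect of the interaction at all other sites. Translation invariance will provide a closed estimate for it.

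For continuous kernels on $\{0\le s\le t\le T\}$, set
$$
\begin{gathered}
(a\circ b)(t,s):=\int_s^ta(t,u)b(u,s)\,du\,,
\\
a^\sharp(\lambda):=\sup_{\lambda\le t\le T}|a(t,t-\lambda)|\,,\qquad\|a\|_T:=\int_0^Te^\lambda a^\sharp(\lambda)\,d\lambda\,.
\end{gathered}
$$
Then $\|a\circ b\|_T\le\|a\|_T\|b\|_T$ and $\sup|a\circ b|\le\|b\|_T\sup|a|$. Let
$$
\chi(r):=\hat\rho(r)=e^{-r^2/2}\le e^{2-2r}\,,\qquad\chi_r(t,s):=\chi(r+t-s)\,,
$$
so that $\|\chi_r\|_T\le8e^{-2r}$.

\begin{Prop}\label{P-Decay}
There are absolute constants $U_0,C_0>0$, and a choice of $C$ in \eqref{Eps}, with the following property. If $|U|\le U_0$ and $\eps\le1$, then, for all $r\in\bR$,
\begin{equation}\label{Decay}
\|\alpha_r-\chi_r\|_T\le(C_0|U|+\eps)e^{2|r|}\,,\qquad\|\alpha_r\|_T\le10e^{2|r|}\,.
\end{equation}
\end{Prop}

\begin{proof}
We first prove \eqref{Decay} under the additional assumption $\|\alpha_0\|_T\le11$, with $U_0\le1/132$.

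Differentiating $u\mapsto S(u)^*\phi_\si(f_r,t)S(u)$ gives, for $0\le s\le s'\le t$,
\begin{equation}\label{YF}
S(s')^*\phi_\si(f_r,t)S(s')=S(s)^*\phi_\si(f_r,t)S(s)-iU\int_s^{s'}\alpha_r(t,u)\zeta_\si(u)\,du\,.
\end{equation}
Let $M(t,s)$ be the largest of the norms $\|\{\psi_\si(t)^\#,\psi_{\si'}(s)^\#\}\|$. The fields $\psi$ have norm $1$. By the Leibniz rule,
$$
\|\{\zeta_\si(t),\psi_{\si'}(s)^\#\}\|\le3M(t,s)\,,\qquad\|\{\zeta_\si(t),\zeta_\si(s)^*\}\|\le9M(t,s)\,.
$$
Take $s'=t$ and $r=0$ in \eqref{YF}, and form the anticommutator with $\psi_{\si'}(s)^\#$. This gives the linear inequality
\begin{equation}\label{MIneq}
M\le|\alpha_0|+3|U|\,|\alpha_0|\circ M\,,
\end{equation}
whence $\|M\|_T\le22$. Define
$$
\ell_1(t,s):=\om_*(\{\zeta_\si(t),\psi_\si(s)^*\})\,,\qquad\ell_2(t,s):=\om_*(\{\zeta_\si(t),\zeta_\si(s)^*\})\,.
$$
Then $\|U\ell_1\|_T\le66|U|\le\frac12$. Thus $1-iU\ell_1$ is invertible for the product $\circ$, and
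$$
\Sigma:=(1-iU\ell_1)^{-1}\circ\ell_2\quad\text{ satisfies }\quad\|\Sigma\|_T\le396\,,\quad U^2\|\Sigma\|_T\le\tfrac12\,.
$$

Now consider the following functions of the original, translation-invariant model:
$$
A_r(t,s):=\om(\{c_\si(f_r,t),c_{0\si}^*(s)\})\,,\qquad B_r(t,s):=\om(\{c_\si(f_r,t),\eta_{0\si}^*(s)\})\,.
$$
Take $s'=t$ in \eqref{YF}, and form the anticommutators with $\psi_\si(s)^*$ and with $\zeta_\si(s)^*$. In the second case, the first term on the right hand side contributes $\alpha_r(t,s)(\psi_{-\si}(s)^*\psi_{-\si}(s)-\nu)$. Its expectation is $O(\eps)$, by Lemma \ref{L-Model} and \eqref{Dens}. Using Lemma \ref{L-Model} for the left hand sides, we find that
$$
A_r=\alpha_r\circ(1-iU\ell_1)+O(\eps)\,,\qquad B_r=-iU\alpha_r\circ\ell_2+O(\eps)\,,
$$
uniformly in $r,t,s$. Consequently
\begin{equation}\label{Self}
\alpha_r=A_r\circ(1-iU\ell_1)^{-1}+O(\eps)\,,\qquad iUB_r=U^2A_r\circ\Sigma+O(\eps)\,.
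\end{equation}

The sesquilinear form $(f,g)\mapsto\om(\{c_\si(f,t),c_\si(g,s)^*\})$ is that of a Fourier multiplier, which commutes with $h$. Hence \eqref{Heis} implies that
$$
(\partial_s+\partial_r)A_r(t,s)=iUB_r(t,s)\,,\qquad A_r(t,t)=\int e^{-irE(k)}dk\,.
$$
Integrate along characteristics, and use \eqref{CLT} and \eqref{Self}. The result is
$$
A_r=\chi_r+Z_r+(\cT A)_r\,,\qquad\sup|Z_r|\le\eps e^{|r|}\,,
$$
where
$$
(\cT A)_r(t,s):=-U^2\iint_{s<u<u'<t}A_{r+u-s}(t,u')\Sigma(u',u)\,du\,du'\,.
$$
We iterate this identity. In $\cT^j$, the index $r$ is shifted by $j$ nonnegative increments whose sum is at most $T$. Therefore
$$
|(\cT^jZ)_r|\le\eps e^{|r|+T}\frac{(U^2\|\Sigma\|_TT)^j}{j!}\,,
$$
and likewise $\cT^jA\to0$, since $|A|\le2$. Next, let $w(\lambda):=e^{-2\lambda}$, and denote by $\star$ the convolution on $[0,T]$. If $a_r^\sharp\le e^{-2r}b$ for all $r$, then $(\cT a)_r^\sharp\le U^2e^{-2r}\,b\star\Sigma^\sharp\star w$. Since $\chi_r^\sharp\le8e^{-2r}w$ and $\int_0^\infty e^\lambda w(\lambda)d\lambda=1$, we obtain
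$$
\|(\cT^j\chi)_r\|_T\le8e^{-2r}(U^2\|\Sigma\|_T)^j\,.
$$
Summing over $j$ gives $\|A_r-\chi_r\|_T\le(16\cdot396\,U^2+\eps)e^{2|r|}$. Together with the first identity in \eqref{Self} and the bound $\|(1-iU\ell_1)^{-1}-1\|_T\le132|U|$, this proves the first inequality in \eqref{Decay}. The second follows if we choose $U_0\le1/C_0$.

It remains to remove the additional assumption. The argument above applies with any $T'\le T$ in the place of $T$, and with the same $\eps$. It shows that $\|\alpha_0\|_{T'}\le11$ implies $\|\alpha_0\|_{T'}\le10$. The function $T'\mapsto\|\alpha_0\|_{T'}$ is continuous and vanishes at $0$, so that it never exceeds $10$.
\end{proof}

\subsection{Identifying the collision integral}

We first write \eqref{Boltz} in Fourier variables. Let $0\le F\le1$ and $p_F:=\widehat{\rho F}$. This function belongs to $L^2\cap L^\infty$, and Fourier inversion gives
\begin{equation}\label{RFourier}
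R[F](E)=\int_\bR e^{-i\lambda E}\,(\chi-p_F)(\lambda)\,\overline{p_F(\lambda)}^{\,2}d\lambda\,.
\end{equation}
It follows that $\widehat{\rho Q(F)}=\cQ(p_F)$, where
$$
\begin{aligned}
\cQ(p)(r)&:=\int_\bR\Pi\big(p(r+\lambda),p(\lambda),\chi(r+\lambda),\chi(\lambda)\big)\,d\lambda\,,
\\
\Pi(g,g_0,a,a_0)&:=(a-g)(a_0-g_0)\bar g_0^2-gg_0(\bar a_0-\bar g_0)^2\,.
\end{aligned}
$$
The polynomial $\Pi$ vanishes when $a=a_0=0$. Hence, on bounded sets,
\begin{equation}\label{PiLip}
\begin{aligned}
|\Pi(g,g_0,a,a_0)-\Pi(g',g_0',a',a_0')|\le\ &C(|a|+|a_0|)(|g-g'|+|g_0-g_0'|)
\\
&+C(|a-a'|+|a_0-a_0'|)\,.
\end{aligned}
\end{equation}
In particular, $\cQ(p)$ is defined and bounded by $C$ for every continuous $p$ with $|p|\le1$. For two such functions,
\begin{equation}\label{QLip}
|||\cQ(p)-\cQ(p')|||\le C|||p-p'|||\,,
\end{equation}
because $\int(\chi(r+\lambda)+\chi(\lambda))(e^{4|r+\lambda|}+e^{4|\lambda|})d\lambda\le Ce^{4|r|}$.

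\begin{Prop}\label{P-Cons}
For $|U|\le U_0$ and $0\le t\le T$, the function $p(t)=\widehat{\cN(t)}$ satisfies
$$
|||\partial_tp(t)-U^2\cQ(p(t))|||\le C|U|^3+CU^2e^{-2t}+\eps\,.
$$
\end{Prop}

\begin{proof}
By \eqref{Heis} and translation invariance,
\begin{equation}\label{Current}
\partial_tp(t,r)=U\big(J(r)+\overline{J(-r)}\big)\,,\qquad J(r):=i\om(\eta_{0\up}^*(t)c_\up(f_r,t))\,.
\end{equation}
The left hand side of the claimed inequality is therefore bounded by a constant. We may thus assume that $\eps\le1$, and use \eqref{Decay}. By Lemma \ref{L-Model},
$$
J(r)=i\om_*(S(t)^*XS(t))+O(\eps)\,,\qquad X:=(\phi_\dn(t)^*\phi_\dn(t)-\nu)\,\phi_\up(t)^*\phi_\up(f_r,t)\,.
$$
The Duhamel formula then gives
$$
J(r)=i\om_*(X)+U\int_0^t\om_*\big(S(s)^*[X,V(s)]S(s)\big)\,ds+O(\eps)\,.
$$
By the Leibniz rule, $[X,V(s)]$ is a linear combination of products of six fields, with coefficients of total size at most $C(|\alpha_0(t,s)|+|\alpha_r(t,s)|)$. By \eqref{YF} and \eqref{Decay},
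\begin{equation}\label{Dress}
\|S(s)^*\phi_\si(f_r,t')S(s)-\phi_\si(f_r,t')\|\le10|U|e^{2|r|}\qquad\text{ for }0\le s\le t'\le T\,.
\end{equation}
We apply this to each of the six fields, and integrate in $s$ with \eqref{Decay}:
\begin{equation}\label{JExp}
J(r)=i\om_*(X)+U\int_0^t\om_*([X,V(s)])\,ds+O(U^2e^{4|r|}+\eps)\,.
\end{equation}

The remaining expectations are given by Wick's rule. Set
$$
g_r(s):=\om_*(\phi_\si(s)^*\phi_\si(f_r,t))\,,\quad\tilde g_r(s):=\alpha_r(t,s)-g_r(s)\,,
$$
and let $b_s:=\om_*(\phi_\si(s)^*\phi_\si(s))-\nu$, which is real. From \eqref{Dress}, Lemma \ref{L-Model}, \eqref{Dens} and \eqref{TwoTime}, we deduce that
\begin{equation}\label{gApprox}
|b_s|\le C|U|+\eps\,,\qquad|g_r(s)-p(t,r+t-s)|\le C|U|(e^{2|r|}+t-s)+\eps\,.
\end{equation}

One has $\om_*(X)=b_tg_r(t)$. The contribution of this term to $J(r)+\overline{J(-r)}$ is
$$
ib_t\big(g_r(t)-\overline{g_{-r}(t)}\big)=O\big((U^2+\eps)e^{2|r|}\big)\,,
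$$
by \eqref{gApprox} and the identity $p(t,r)=\overline{p(t,-r)}$.

Next, the two spins are independent in $\om_*$. Omitting the argument $s$, we find that
$$
\begin{aligned}
\om_*(XV(s))&=\big(b_sg_r(t)+\tilde g_r\overline{g_0}\big)\big(b_sb_t+\tilde g_0\overline{g_0}\big)\,,
\\
\om_*(V(s)X)&=\big(b_sg_r(t)+g_r\overline{\tilde g_0}\big)\big(b_sb_t+g_0\overline{\tilde g_0}\big)\,.
\end{aligned}
$$
Since $\tilde g_r\overline{g_0}-g_r\overline{\tilde g_0}=\alpha_r\overline{g_0}-g_r\overline{\alpha_0}$, this gives
$$
\om_*([X,V(s)])=\Pi(g_r,g_0,\alpha_r,\alpha_0)+O\big(|b_s|(|\alpha_r|+|\alpha_0|)\big)\,.
$$
Set $\lambda=t-s$. By \eqref{PiLip}, \eqref{gApprox} and both inequalities in \eqref{Decay},
$$
\begin{aligned}
\int_0^t\om_*([X,V(s)])\,ds=\ &\int_0^t\Pi\big(p(t,r+\lambda),p(t,\lambda),\chi(r+\lambda),\chi(\lambda)\big)\,d\lambda
\\
&+O\big((|U|+\eps)e^{4|r|}\big)\,.
\end{aligned}
$$
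Here the factor $t-s$ in \eqref{gApprox} is absorbed by the weight $e^\lambda$ in $\|\cdot\|_T$. Extending the last integral to $(0,+\infty)$ costs $O(e^{2|r|-2t})$. Its complex conjugate, with $r$ changed into $-r$, is the integral of the same function over $(-\infty,0)$. The two halves add up to $\cQ(p(t))(r)$, and the proposition follows from \eqref{Current} and \eqref{JExp}.
\end{proof}

Let $F'$ be any solution of \eqref{Boltz} with values in $[0,1]$, and let $0\le t_0\le t\le T$. Proposition \ref{P-Cons}, the bound \eqref{QLip} and Gronwall's lemma imply that
\begin{equation}\label{Window}
\begin{aligned}
&|||\cN(t)-\rho F'(U^2(t-t_0))|||
\\
&\qquad\le e^{CU^2(t-t_0)}\Big(|||\cN(t_0)-\rho F'(0)|||+CU^2+(C|U|^3+\eps)(t-t_0)\Big)\,.
\end{aligned}
\end{equation}
Take $t_0=0$, $T=t$ and $F'=F$. By \eqref{CLT}, one has $|||\cN(0)-\rho F^{in}|||\le Cd^{-1/2}$. This proves statement (i).

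\subsection{Using the entropy}

Estimate \eqref{Window} can be started at any time $t_0$. To exploit this, we need convergence to equilibrium for \eqref{Boltz}, uniformly over a weakly compact set of data. We use the classical entropy and compactness method; see \cite{LuWennberg} for the Fermi--Dirac gas in the continuum.

Assume that $F^{in}$ is not identically $0$ or $1$. Let $\cX$ be the set of measurable functions $F:\bR\to[0,1]$ with the same values of $\int F\rho$ and $\int EF\rho$ as $F^{in}$. It is weakly-$*$ compact in $L^\infty(\bR)$.

\begin{Lem}\label{L-Entropy}
The set $\cX$ contains exactly one Fermi--Dirac distribution $F^{eq}$. As $\tau\to+\infty$, the solutions of \eqref{Boltz} with data in $\cX$ converge to $F^{eq}$ in $L^2(\rho\,dE)$, uniformly with respect to the data.
\end{Lem}

\begin{proof}
Let $\fm$ be the finite measure $2\pi\delta(E_1+E_2-E_3-E_4)\prod_j\rho_jdE_j$. Set
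$$
\begin{gathered}
I_+:=\tilde F_1\tilde F_2F_3F_4\,,\qquad I_-:=F_1F_2\tilde F_3\tilde F_4\,,
\\
\cS(F):=-\int(F\log F+\tilde F\log\tilde F)\rho\,dE\,,\qquad\cD(F):=\tfrac14\int(I_+-I_-)^2d\fm\,.
\end{gathered}
$$
By symmetry,
$$
\int\varphi\,Q(F)\rho\,dE=\tfrac14\int(\varphi_1+\varphi_2-\varphi_3-\varphi_4)(I_+-I_-)\,d\fm\,.
$$
The choices $\varphi=1$ and $\varphi=E$ show that $\cX$ is invariant under the flow. The choice $\varphi=\log(\tilde F/F)$ gives
\begin{equation}\label{HThm}
\cS(F(\tau'))-\cS(F(\tau))\ge\int_\tau^{\tau'}\cD(F(s))\,ds\,,\qquad\tau\le\tau'\,,
\end{equation}
because $(a-b)\log(a/b)\ge(a-b)^2$ on $(0,1]^2$. This computation is valid for data bounded away from $0$ and $1$, a property which persists on bounded time intervals. The general case follows by continuity of the flow in $L^\infty$.

Let $F^{(j)}\in\cX$ satisfy $\cD(F^{(j)})\to0$. Such sequences exist by \eqref{HThm}, since $0\le\cS\le\log2$. After extraction, $F^{(j)}$ converges weakly-$*$ to some $F\in\cX$. We claim that $F$ is a Fermi--Dirac distribution and that the convergence is strong.

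First,
$$
I_+-I_-=F_3F_4(1-F_1-F_2)-F_1F_2(1-F_3-F_4)\,.
$$
Each monomial involves at most three of the variables, and any three are coordinates on the support of $\fm$. This expression therefore passes to the weak limit, and $I_+=I_-$ holds $\fm$-a.e. for $F$. In particular
$$
F\,\Gamma[F]=R[F]\ \text{ a.e.,}\qquad\text{ where }\Gamma[F]:=R[F]+R[1-F]\,.
$$
The functions $R[F]$ and $\Gamma[F]$ are continuous, by \eqref{RFourier}.

Suppose that $\Gamma[F](E_0)=0$ for some $E_0$. Let $A$ and $B$ be the sets of density points of $\{F>0\}-E_0$ and $\{F<1\}-E_0$. Both are nonempty, and their union has full measure. The set $\cO_A:=\{y:|A\cap(y-A)|>0\}$ is open and contains $A+A$. The equality $R[F](E_0)=0$ means that $\cO_A\cap B$ is negligible, whence $\cO_A\subset A$. Thus $\cO_A$ is an open additive semigroup. The same holds for $\cO_B\subset B$, and these two open sets are disjoint. An open semigroup containing a positive number contains all large positive numbers, and similarly for negative numbers. Hence $\cO_A$ and $\cO_B$ lie on opposite sides of $0$, and so do $A$ and $B$. This means that $F$ is the indicator function of a half-line with endpoint $E_0$. The function $(E-E_0)(F^{in}-F)\rho$ then has constant sign and zero integral. It follows that $F^{in}=F$ a.e., which contradicts the continuity of $F^{in}$.

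Therefore $\Gamma[F]>0$, and we may take $F=R[F]/\Gamma[F]$, which is continuous. Then $I_+=I_-$ everywhere on the support of $\fm$. The open set $\{0<F<1\}$ is nonempty. If it had a boundary point $E_1$, we could choose $E_2,E_3,E_4$ inside it, with $E_3$ close to $E_1$ and $E_1+E_2=E_3+E_4$. Exactly one of $I_\pm$ would then vanish. So $0<F<1$ everywhere, and the continuous function $\varphi=\log(\tilde F/F)$ satisfies $\varphi_1+\varphi_2=\varphi_3+\varphi_4$. It is thus affine, and $F=:F^{eq}$ is a Fermi--Dirac distribution. By Taylor's formula and the two constraints defining $\cX$,
\begin{equation}\label{Pinsker}
\cS(F^{eq})-\cS(F')\ge2\int(F'-F^{eq})^2\rho\,dE\qquad\text{ for all }F'\in\cX\,.
\end{equation}
This also proves the uniqueness of $F^{eq}$.

To prove strong convergence, set $w_j:=F^{(j)}-F^{eq}$ and $v_j:=\widehat{\rho w_j}$, and write $p:=p_{F^{eq}}$. The sequence $v_j$ is bounded in $L^2\cap L^\infty$ and tends to $0$ pointwise. By \eqref{RFourier}, for any $F'\in\cX$,
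$$
\Gamma[F'](E)=\int e^{-i\lambda E}\chi\,\big(\overline{p_{F'}}^{\,2}+\chi p_{F'}-2|p_{F'}|^2\big)\,d\lambda\,.
$$
Hence $\Gamma[F^{(j)}]\to\Gamma[F^{eq}]$ uniformly, and
$$
\int w_jF^{(j)}\Gamma[F^{(j)}]\rho\,dE=\int w_j^2\,\Gamma[F^{eq}]\rho\,dE+o(1)\,.
$$
On the other hand,
$$
\int w_jR[F^{(j)}]\rho\,dE=\int v_j(\chi-p-v_j)(\bar p+\bar v_j)^2d\lambda=-\int|v_j|^4d\lambda+o(1)\,,
$$
since $v_j\chi$ and $v_jp$ tend to $0$ in $L^2$. Finally $|\int w_jQ(F^{(j)})\rho\,dE|\le C\cD(F^{(j)})^{1/2}\to0$. As $Q(F)=R[F]-F\Gamma[F]$, we conclude that
$$
\int w_j^2\,\Gamma[F^{eq}]\rho\,dE+\int|v_j|^4d\lambda\to0\,.
$$
Thus $w_j\to0$ in $\rho\,dE$-measure, and $\cS(F^{(j)})\to\cS(F^{eq})$.

It follows that, for each $\delta>0$, the functional $\cD$ has a positive lower bound $\kappa_\delta$ on $\{F\in\cX:\cS(F)\le\cS(F^{eq})-\delta\}$. By \eqref{HThm}, every solution in $\cX$ lies outside this set for $\tau>\log2/\kappa_\delta$. We conclude with \eqref{Pinsker}.
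\end{proof}

Suppose now that \eqref{Unif} fails. Then there are $\delta>0$, nonzero couplings $U_j\to0$, times $t_j$, and parameters $d_j,L_j$ such that
\begin{equation}\label{Contra}
|||\cN_j(t_j)-\rho F(U_j^2t_j)|||\ge\delta\,.
\end{equation}
We may take $d_j\to\infty$ so fast that the last term in \eqref{MainEst} with $t=t_j$, and the quantity $\eps$ in \eqref{Window} with $T=t_j$, are both at most $|U_j|^3$. Statement (i) then forces $U_j^2t_j\to\infty$. By Lemma \ref{L-Entropy}, $F(U_j^2t_j)\to F^{eq}$, and there is $\tau>0$ such that
$$
|||\rho F'(\tau)-\rho F^{eq}|||\le\delta/2\qquad\text{ for every solution $F'$ with }F'(0)\in\cX\,.
$$

Set $s_j:=t_j-\tau/U_j^2$, which is positive for large $j$. The measure $\cN_j(s_j)$ is dominated by the law of $E(k)$, which has second moment $1$ and converges weakly to $\rho$. After extraction, $\cN_j(s_j)$ therefore converges weakly, together with its first moment, to $\rho F'(0)$ for some $F'(0)$ with values in $[0,1]$. The mass of $\cN_j(t)$ is conserved. By conservation of $H$, its first moment varies by at most $|U_j|$ over all times. Hence $F'(0)\in\cX$.

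Applying \eqref{Window} with $t_0=s_j$ and $t=t_j$ shows that $|||\cN_j(t_j)-\rho F'(\tau)|||\to0$. This contradicts \eqref{Contra}, and proves \eqref{Unif}. Statement \eqref{Therm} follows from \eqref{Unif} and Lemma \ref{L-Entropy}. The proof of Theorem \ref{T-Main} is complete.

\section{Remarks on Theorem \ref{T-Main} and its Proof}

\subsection{On the sense of the convergence}

Theorem \ref{T-Main} controls the averages $\int\varphi(E(k))N(t,k)dk$ for bounded continuous $\varphi$. It makes no claim on $N(t,k)$ at an individual momentum. The test functions $e^{-irE}$ have a direct meaning: by \eqref{TwoTime}, the on-site Green function satisfies
$$
|\om(c_{0\si}^*(t-r)c_{0\si}(t))-\widehat{\cN(t)}(r)|\le|U||r|\,.
$$
In the limit \eqref{Therm}, this local quantity therefore tends to its thermal value $\widehat{\rho F^{eq}}(r)$. The inverse temperature $\beta$ may be zero or negative, depending on the initial energy.

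The order of the limits in \eqref{Unif} matters. For fixed $d$ and $L$, the dynamics is quasi-periodic, and $\cN(t)$ returns arbitrarily close to $\cN(0)$ at arbitrarily large times. Unless $F^{in}=F^{eq}$, the supremum over $t$ cannot be taken first.

\subsection{On the use of commutator norms}

Cutting the bonds in one direction changes the Hamiltonian by $\dG(\sk^\mu)$, whose norm grows with the volume. The usual Lieb--Robinson bounds remove the volume, but their velocity is proportional to $\sum_y|h_{0y}|=\sqrt{2d}$. Lemma \ref{L-Comm} involves only $\|\sk^\mu\|=O(d^{-1/2})$. Even so, its first order part alone would give an error $O(d^{-1/2})$ in each direction, hence $O(1)$ after the orthogonal summation over $\mu$. One has to compute the first order term by independence and estimate the double commutator. The same mechanism accounts for the double commutators in \cite{GJP}.

The passage to long times involves a similar choice. Estimating the interaction in \eqref{Heis} by its norm reaches only times of order $1/|U|$. In section \ref{SS-Decay}, inequality \eqref{MIneq} is linear because fermion fields are bounded, and it involves only the anticommutator $\alpha_0$. No decay of the two-point function $g_0$ is needed, and hence no smoothness of the occupation numbers at positive times. This is why the constant in front of $|U|^3$ in Proposition \ref{P-Cons} does not depend on time, and why \eqref{Window} can be restarted indefinitely.

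\section{Conclusion and Perspectives}

We have derived the Boltzmann--Nordheim equation \eqref{Boltz} from the Hubbard dynamics in high dimension, with an error $O(U)$ on arbitrary intervals of kinetic time. We have also shown that, in infinite dimension, the energy distribution relaxes to the Fermi--Dirac law up to an error which vanishes with $U$, and remains close to it at all later times.

Two questions are left open. The first is the kinetic limit at fixed dimension, where the collision integral retains conservation of momentum. Our condition $\log d\ge C'U^{-2}$ comes from the growth in time of the constants in Lemmas \ref{L-Volterra}, \ref{L-Comm} and \ref{L-Model}, none of which uses dispersion. The second is whether, at a fixed small $U$ and for $d=\infty$, the state converges exactly to a thermal state of the interacting system as $t\to\infty$. That would require a stability analysis near the interacting equilibria, which Proposition \ref{P-Cons} does not provide.

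\end{document}
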